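\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prob}{Problem}

\begin{document}

\title[Symmetry breaking for spectrograms]
{Symmetry and symmetry breaking in the optimization of time-frequency
concentration with a free window}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We study an eigenvalue optimization problem for time-frequency localization
operators: choose a set $D\subset\R^{2d}$ of volume $A$, a signal and a window
so that $D$ carries as much of the spectrogram as possible. For the Gaussian
window, Nicola and Tilli showed that balls and Gaussian signals are optimal.

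We prove that their bound does not extend to arbitrary windows. It holds for all
windows if $D$ is a ball, and also if $D$ is any set of small volume. Beyond an
explicit volume ($A>4$ when $d=1$) it fails, and sets with a threefold symmetry
do better than balls. For $d=1$ even the exponential rate at which the
concentration tends to one exceeds the Gaussian rate.
\end{abstract}

\keywords{Optimal shape, localization operator, ambiguity function,
Faber--Krahn inequality, symmetry breaking}

\maketitle

\section{Problem and Main Results}\label{secintro}

This paper is about an eigenvalue optimization problem from signal analysis.
In the language of that subject it reads:
\begin{quote}{\bf Problem (P) }
Design a signal, an analyzing window and a region of prescribed area in the
time-frequency plane, so that the region captures the largest possible fraction
of the energy.
\end{quote}
To make this precise, for $z=(x,\omega)\in\R^{2d}$ and $f,g\in L^2(\R^d)$ put
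$$\pi(z)g(t)=e^{2\pi i\omega\cdot(t-x/2)}g(t-x),\qquad
V(f,g)(z)=\ip{f}{\pi(z)g}.$$
Up to a phase, $V(f,g)$ is the short-time Fourier transform of $f$ with window
$g$, and $V(f,f)$ is the radar ambiguity function of $f$. A {\em pair} $(f,g)$
will always consist of unit vectors. Its {\em spectrogram} $u=|V(f,g)|^2$
satisfies $0\le u\le1$ and $\int u=1$. For measurable $D\subset\R^{2d}$ of
finite volume $|D|$, let $\lambda(D,g)$ be the largest eigenvalue of the
localization operator $f\mapsto\int_DV(f,g)(z)\,\pi(z)g\,dz$. We are interested
in
\begin{equation}\label{eqLambda}
\Lambda(A)=\sup_{|D|=A,\ \|g\|=1}\lambda(D,g)
=\sup_{|D|=A,\ (f,g)}\ \int_Du,\qquad A>0.
\end{equation}

There is an obvious candidate. Throughout we write
$$r=\pi|z|^2,\qquad B_R=\{r<R\},\qquad |B_R|=R^d/d!.$$
The Gaussian $\ph(t)=2^{d/4}e^{-\pi|t|^2}$ has spectrogram
$u_0=|V(\ph,\ph)|^2=e^{-r}$. Therefore $\Lambda(A)\ge G(A)$, where
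$$G(A)=\int_{B_R}u_0\quad\text{for }|B_R|=A.$$
For $d=1$ this is $G(A)=1-e^{-A}$. The Faber--Krahn inequality of Nicola and
Tilli [NT] states that $\lambda(D,\ph)\le G(|D|)$ for every $D$.
\begin{quote}{\bf Problem (M) }
Does this inequality hold for every window? In other words, is
$\Lambda(A)=G(A)$?
\end{quote}

The problem has a large symmetry group. We call $(f,g)$ {\em equivalent} to
$$(c_1\pi(z_1)Uf,\ c_2\pi(z_2)Ug),\qquad |c_1|=|c_2|=1,\quad
U\text{ metaplectic}.$$
The spectrograms of equivalent pairs differ by an affine symplectic change of
variables. A pair equivalent to $(\ph,\ph)$ is called {\em Gaussian}.

Our approach comes from the work of Chanillo, Grieser, Imai, Kurata and Ohnishi
on composite membranes [CGIKO]. They optimize jointly over the set and the
function, so that the set can be replaced by a level set of the function. They
prove symmetry breaking by comparing the symmetric configuration with a state
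that oscillates in the angular variable. We use both devices. In our problem
neither suffices alone: the angular perturbation lowers the integral over the
ball, and it wins only after the ball has been replaced by a level set.

Problem (M) splits into three questions:
\begin{enumerate}
\item[(BA)] If $D$ is a ball, is a Gaussian pair the best one?
\item[(SY)] Is the ball the best set of its volume?
\item[(EX)] Does $1-\Lambda(A)$ at least decay at the same exponential rate as
$1-G(A)$?
\end{enumerate}

The answer to (BA) is yes, for every radius and in every dimension.

\begin{theorem}\label{thball}
For every pair and every $R>0$,
$$\int_{B_R}|V(f,g)|^2\le G(|B_R|).$$
Equality holds if and only if $f$ and $g$ are both multiples of $\pi(w)\ph$ for
one $w\in\R^{2d}$.
\end{theorem}

The answer to (SY) depends on the volume. For small sets we have
{\em symmetry preservation}, with no assumption on the shape of the set or on
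the regularity and decay of the window.

\begin{theorem}\label{thsmall}
There is $A_0=A_0(d)>0$ such that $\Lambda(A)=G(A)$ for $0<A\le A_0$. In this
range the supremum in \eqref{eqLambda} is attained only when $(f,g)$ is Gaussian
and $D$ is, up to a null set, a superlevel set of its spectrogram.
\end{theorem}

For large sets we have {\em symmetry breaking}, so the answer to Problem (M) is
negative.

\begin{theorem}\label{thbreak}
\begin{enumerate}
\item[(a)] If $A>(2d+2)^d/d!$ then $\Lambda(A)>G(A)$.
\item[(b)] If $A>(2d+4)^d/d!$ then there are a unit vector $f$ and a set $D$ of
volume $A$ with $\int_D|V(f,f)|^2>G(A)$.
\end{enumerate}
In both cases the functions can be taken arbitrarily close to $\ph$ in the
Schwartz space.
\end{theorem}

For $d=1$ the thresholds are $4$ and $6$. The sets we construct have a threefold
symmetry in (a) and a fourfold symmetry in (b). By Theorem \ref{thball}, neither
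a ball nor an affine symplectic image of a ball is optimal in these ranges.

The gain in Theorem \ref{thbreak} is not merely a correction of lower order, since
(EX) also has a negative answer.

\begin{theorem}\label{thexp}
For $d=1$,
$$\liminf_{A\to\infty}\ \frac1A\log\frac1{1-\Lambda(A)}\ \ge\ \frac{35\pi}{108}>1.$$
\end{theorem}

By the usual characterization of majorization, the identity $\Lambda\equiv G$
would be equivalent to
\begin{equation}\label{eqconvex}
\int\Phi(u)\le\int\Phi(u_0)
\end{equation}
for all pairs and all continuous convex $\Phi$ with $\Phi(0)=0$. Thus
\eqref{eqconvex} is false in general. It is true for powers: Lieb [L] proved
that $\int|V(f,g)|^p$ is at most $(2/p)^d$ for $p\ge2$ and at least $(2/p)^d$
for $1\le p\le2$. Our examples show that this range of exponents cannot be
enlarged.

\begin{prop}\label{proplieb}
For every $p\in(0,1)$ there is a unit vector $f$ with
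$\int|V(f,f)|^p<(2/p)^d$.
\end{prop}

The constant $A_0$ in Theorem \ref{thsmall} comes from a compactness argument,
and we do not determine the exact volume at which the transition takes place.
See Section \ref{secopen}.
\vspace{\baselineskip}

Localization operators were studied by Daubechies [D], who diagonalized them for
the Gaussian window and a disc. For the Gaussian window, \eqref{eqconvex} is due
to Lieb and Solovej [LS]. The optimality of balls for that window was
conjectured in [AS] and proved in [NT], and its stability was proved in [GGRT].
The question of optimizing the window as well is raised in [AS]. Existence of
maximizers of $\int_D|V(f,f)|^p$ for a fixed set $D$ was proved in [NRT];
Theorem \ref{thball} identifies them for balls and $p=2$. We deduce that theorem
from the corresponding result for the Wigner distribution, due to Flandrin [Fl]
and Lieb and Ostrover [LO], by means of the beam splitter identity of quantum
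optics (see [VC]). The same identity shows that \eqref{eqconvex} is a special
case of the conjecture in [VJC] that the Gaussian majorizes every nonnegative
Wigner function. Hence that conjecture fails even for states obtained from a
product state by a balanced beam splitter. To our knowledge, Theorems
\ref{thball}--\ref{thexp} are new.
\vspace{\baselineskip}

Section \ref{secbasic} contains the reduction to level sets and the proof of
Theorem \ref{thball}. Theorems \ref{thsmall} and \ref{thbreak} and Proposition
\ref{proplieb} are proved in Section \ref{secsymm}, and Theorem \ref{thexp} in
Section \ref{seclarge}. Section \ref{secopen} lists open problems. The standard
formulas we need, and an estimate for Laguerre functions, are in the Appendix.

\section{Basic results}\label{secbasic}

Positive constants $c,C$ depend only on $d$ and may change from line to line.

\subsection{Reduction to level sets}
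For a pair with spectrogram $u$ put
$$J(f,g;R)=\int(u-e^{-R})_+,\qquad J_0(R)=J(\ph,\ph;R).$$
Equivalent pairs have the same $J$. We have
\begin{equation}\label{eqJ0}
J_0(R)=G(|B_R|)-e^{-R}|B_R|=(1+o(1))\frac{R^{d+1}}{(d+1)!}\qquad(R\to0).
\end{equation}
If $|D|=|B_R|$ then $\int_D(u-e^{-R})\le J(f,g;R)$, that is,
\begin{equation}\label{eqbath}
\int_Du-G(|D|)\le J(f,g;R)-J_0(R).
\end{equation}
Equality holds exactly when $\{u>e^{-R}\}\subset D\subset\{u\ge e^{-R}\}$ up to
null sets. This form of the bathtub principle removes $D$ from the problem.

The level sets of $u$ have an additive structure. For unit vectors let
$\delta(f,g)=(1-|\ip fg|^2)^{1/2}$. This is $2^{-1/2}$ times the
Hilbert--Schmidt distance between the projections onto $f$ and $g$, so it obeys
the triangle inequality. Put
$$s(z)=\delta(f,\pi(z)g)=\sqrt{1-u(z)},\qquad \rho(z)=\delta(g,\pi(z)g).$$
Since $\pi(z)\pi(w)$ is a unimodular multiple of $\pi(z+w)$, the function $\rho$
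is even, and
\begin{equation}\label{eqtri}
\rho(z+w)\le\rho(z)+\rho(w),\qquad
|s(z)-s(w)|\le\rho(z-w)\le s(z)+s(w).
\end{equation}

\subsection{Balls. Proof of Theorem \ref{thball}}
The Wigner distribution of $h\in L^2(\R^d)$ is
$$Wh(x,\omega)=\int h(x+y/2)\overline{h(x-y/2)}\,e^{-2\pi i\omega\cdot y}\,dy.$$
It satisfies $|Wh|\le2^d\|h\|^2$, and $W\ph=2^de^{-2r}$. The theorem of Flandrin
and Lieb--Ostrover [Fl], [LO] states that for every ball $B$ centered at the
origin
\begin{equation}\label{eqLO}
\int_BWh\le\|h\|^2\int_BW\ph,
\end{equation}
with equality only for multiples of $\ph$.

Given a pair, define
$$F_t(y)=f\Big(\frac{t+y}{\sqrt2}\Big)\,g\Big(\frac{t-y}{\sqrt2}\Big),
\qquad\text{so that}\quad\int\|F_t\|^2\,dt=1.$$
In the double integral $\int WF_t(z)\,dt$ substitute $a=(t+y/2)/\sqrt2$ and
$b=(t-y/2)/\sqrt2$. Then $dt\,dy=2^d\,da\,db$, and the integral splits into the
product of
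$$\int f(a+x/\sqrt2)\,\overline{g(a-x/\sqrt2)}\,
e^{-2\pi i\sqrt2\,\omega\cdot a}\,da=V(f,g)(\sqrt2z)$$
and its complex conjugate. Hence
\begin{equation}\label{eqsplit}
\int WF_t(z)\,dt=2^du(\sqrt2z).
\end{equation}
Integrating over $B_{R/2}$ and using \eqref{eqLO} we obtain
$$\int_{B_R}u=\int dt\int_{B_{R/2}}WF_t\le\int_{B_{R/2}}W\ph=G(|B_R|).$$

If equality holds then almost every $F_t$ is a multiple of $\ph$, and
\eqref{eqsplit} gives $u=u_0$. Let $m_f\in\R^{2d}$ be the vector formed by the
means of $|f|^2$ and $|\hat f|^2$, and let $v_f$ be the sum of their variances.
By \eqref{eqmarg} these quantities are finite, and
$$\frac d\pi=\int|z|^2u=v_f+v_g+|m_f-m_g|^2.$$
By Heisenberg's inequality $v_f,v_g\ge d/(2\pi)$, with equality only for
multiples of time-frequency shifts of $\ph$. Also $m_f=m_g$, so the two shifts
agree. The converse is clear.
\qed

\section{Symmetry preservation and symmetry breaking}\label{secsymm}

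\subsection{Symmetry preservation for small sets}
We consider sequences of numbers $R_n>0$ and of pairs $(f_n,g_n)$ with
\begin{equation}\label{eqseq}
R_n\to0,\qquad J(f_n,g_n;R_n)\ge J_0(R_n).
\end{equation}
Theorem \ref{thsmall} rests on a global lemma and a local one.

\begin{lem}\label{lemglobal}
Assume \eqref{eqseq}. After passing to a subsequence and to equivalent pairs, we
have $f_n\to\ph$ and $g_n\to\ph$ in $L^2$.
\end{lem}

\begin{lem}\label{lemlocal}
Assume \eqref{eqseq}, and let $f_n\to\ph$ and $g_n\to\ph$ in $L^2$. Then
$(f_n,g_n)$ is Gaussian for all large $n$.
\end{lem}

The difficulty in Lemma \ref{lemglobal} is that a high level set of $u$ may have
many widely separated components, as it does for a train of pulses. We exclude
this by showing that some sublevel set of $\rho$ almost attains equality in the
Brunn--Minkowski inequality. We then apply the following consequence of the main
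theorem of Figalli and Jerison [FJ]: if $K_n\subset\R^N$ are compact sets of
positive volume with $|K_n+K_n|/|K_n|\to2^N$, then their convex hulls satisfy
$|{\rm co}\,K_n\setminus K_n|/|K_n|\to0$.

In both proofs we mostly omit the index $n$, and $o(1)$ refers to $n\to\infty$.

\begin{proof}[Proof of Lemma \ref{lemglobal}]
{\em Step 1: An almost convex level set.}
Since $u-e^{-R}\le R$, \eqref{eqJ0} and \eqref{eqseq} give
$|\{u>e^{-R}\}|\ge cR^d$. Shifting $f$ and changing its phase, we may assume that
$u(0)>e^{-R}$ and $\ip fg>0$. Then
\begin{equation}\label{eqfg}
s(0)\le\sqrt R,\qquad\|f-g\|^2\le2R.
\end{equation}
Let $p=1-\rho^2=|V(g,g)|^2$. For $\tau<1$ the set $K(\tau)=\{\rho\le\tau\}$ is
compact and symmetric. By \eqref{eqtri},
\begin{equation}\label{eqK0}
\{u>e^{-R}\}\subset K_0:=K(2\sqrt R),\qquad\text{so}\quad|K_0|\ge cR^d.
\end{equation}
Also $K(\tau)+K(\tau)\subset K(2\tau)$. By the Brunn--Minkowski inequality,
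$m(\tau)=|K(\tau)|/\tau^{2d}$ therefore satisfies $m(2\tau)\ge m(\tau)$. Since
$\int p=1$, we have $|K(1/2)|\le4/3$. So the numbers $m(2^j\sqrt R)$, for $j\ge1$
and $2^j\sqrt R\le1/2$, form a nondecreasing sequence between $c$ and $C$.

The number of $j$ with $2^j\sqrt R\le R^{1/4}$ tends to infinity. Hence there is
$\tau=\tau_n\to0$ with
$$m(\tau)\ge c,\qquad m(2\tau)\le(1+o(1))\,m(\tau).$$
Put $K=K(\tau)$ and $H={\rm co}\,K$. By [FJ], $|H\setminus K|=o(|H|)$. For
$z\in H$ the set $H\cap(z-H)$ contains $(z+H)/2$, whose volume is $4^{-d}|H|$.
So for large $n$ it contains a point of $K\cap(z-K)$. It follows that
$\rho\le2\tau$ on $H$.

{\em Step 2: Symplectic normalization.}
By John's theorem $H$ contains a centered ellipsoid $E$ of volume at least
$c\tau^{2d}$. After applying one metaplectic operator to both $f$ and $g$, we may
assume by Williamson's theorem that
$$E=\Big\{\sum_{j=1}^d|z_j|^2/e_j^2\le1\Big\},\qquad z_j=(x_j,\omega_j).$$
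Let $k=\lfloor1/(4\tau)\rfloor$ and $l_j=ke_j$. Then $\prod l_j\ge c$. By
\eqref{eqtri} we have $\rho\le1/2$ on $kE$, that is, $p\ge3/4$ there. Formula
\eqref{eqself} now yields
\begin{equation}\label{eqrho}
\rho(z)^2=\int\big(1-\cos2\pi\sigma(z,w)\big)\,p(w)\,dw
\ge c\min\Big(1,\sum_jl_j^2|z_j|^2\Big),
\end{equation}
where we restricted the integral to $kE$ and rescaled $kE$ to the unit ball.

Take $z\in E$ with $|z_j|=e_j\ge4\tau l_j$. We get
$\min(1,16\tau^2l_j^4)\le C\tau^2$, and so $l_j\le C$ for large $n$. Together
with $\prod l_j\ge c$ this gives $l_j\ge c$ for all $j$. Thus
$\rho(z)^2\ge c\min(1,|z|^2)$, and
\begin{equation}\label{eqK0ball}
K_0\subset\{|z|\le C\sqrt R\}.
\end{equation}

{\em Step 3: Compactness.}
Fix $w\ne0$ and $\theta\in(0,1)$. The points $z$ with
$$1-\cos2\pi\sigma(z,w)\le\theta^2\min(1,R|w|^2)$$
lie in parallel slabs of width $C\theta\min(|w|^{-1},\sqrt R)$ and spacing
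$|w|^{-1}$. These slabs meet the ball in \eqref{eqK0ball} in a set of volume at
most $C\theta R^d$. For a suitable $\theta=\theta(d)$ this is at most $|K_0|/2$,
by \eqref{eqK0}. So the mean of $1-\cos2\pi\sigma(\cdot,w)$ over $K_0$ is at
least $c\min(1,R|w|^2)$. Averaging the identity in \eqref{eqrho} over $K_0$, we
find
$$\int\min(R^{-1},|w|^2)\,p(w)\,dw\le C.$$
By \eqref{eqmarg} and Fubini's theorem there are $x_0,\omega_0$ with
$$\int\min(R^{-1},|t-x_0|^2)\,|g(t)|^2dt+
\int\min(R^{-1},|\xi-\omega_0|^2)\,|\hat g(\xi)|^2d\xi\le C.$$
A common shift of $f$ and $g$ changes neither $u$ nor $\ip fg$, so we may take
$x_0=\omega_0=0$. By the Kolmogorov--Riesz theorem a subsequence of $g_n$
converges in $L^2$ to a unit vector $g_*$. Both $|g_*|^2$ and $|\hat g_*|^2$
have finite second moments. By \eqref{eqfg}, $f_n\to g_*$ as well, and we may
assume that $R^{-1/2}(f_n-g_n)$ converges weakly to some $b_*\in L^2$.

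{\em Step 4: The limit is Gaussian.}
Let $Z(z)=2\pi i\,\omega\cdot t-x\cdot\nabla_t$ be the generator of the group
$\theta\mapsto\pi(\theta z)$. Let $P$ be the orthogonal projection onto
$g_*^\perp$. We claim that for each $z$
\begin{equation}\label{eqliminf}
\liminf_{n\to\infty}\frac{1-u(\sqrt Rz)}{R}\ge q(z):=\|P(b_*-Z(z)g_*)\|^2.
\end{equation}
Write $\tilde g=\pi(\sqrt Rz)g$. The quotient on the left is the squared norm of
$$\frac{f-\ip f{\tilde g}\tilde g}{\sqrt R}
=\frac{f-g}{\sqrt R}-\frac{\tilde g-g}{\sqrt R}+\kappa_n\tilde g,
\qquad\kappa_n=\frac{1-\ip f{\tilde g}}{\sqrt R}.$$
The first two terms on the right tend to $b_*-Z(z)g_*$ as tempered
distributions, and $\tilde g\to g_*$ in $L^2$. Consider a subsequence along which
the norms are bounded. Testing with a Schwartz function not orthogonal to $g_*$
shows that $\kappa_n$ is bounded. So every weak limit has the form
$b_*-Z(z)g_*+\kappa g_*$, and \eqref{eqliminf} follows.

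The quadratic form $Q(z)=\|PZ(z)g_*\|^2$ is positive definite, because $Z(z)$ has
no eigenfunction in $L^2$ for $z\ne0$. Hence $q(z)=Q(z-z_*)+q_*$ for some $z_*$
and some $q_*\ge0$. After a fixed symplectic change of variables,
$Q(z)=\pi\sum\nu_j|z_j|^2$. Then the $j$-th coordinate has variance
$\nu_j/(4\pi)$ under both $|g_*|^2$ and $|\hat g_*|^2$. Heisenberg's inequality
gives $\nu_j\ge1$.

The functions $R^{-1}(u(\sqrt Rz)-e^{-R})_+$ are bounded by $1$. By \eqref{eqK0}
and \eqref{eqK0ball} they are supported in a fixed ball. So \eqref{eqJ0},
\eqref{eqseq}, \eqref{eqliminf} and Fatou's lemma give
$$\frac1{(d+1)!}\le\int(1-q)_+=\frac{(1-q_*)_+^{d+1}}{(d+1)!\,\prod\nu_j}.$$
Therefore all $\nu_j$ equal $1$, and $g_*$ is a multiple of a shift of $\ph$. A
last common shift and change of phase completes the proof.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lemlocal}]
We use the Hermite functions $h_k$ and the variable
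$\zeta=\sqrt\pi(x+i\omega)$ from the Appendix, and we put $\gamma=e^{-r/2}$.

{\em Step 1: Removing the symmetries.}
For a complex symmetric matrix $S$ with $\re S>0$, let $\ph_S$ be the normalized
function proportional to $e^{-\pi t\cdot St}$. Consider
$$(z_1,z_2,S)\mapsto|\ip f{\pi(z_1)\ph_S}|\,|\ip g{\pi(z_2)\ph_S}|.$$
For $f=g=\ph$ this function has a strict maximum at $(0,0,I)$. So for large $n$
it has a local maximum nearby, with value $1-o(1)$. Passing to an equivalent
pair, we may assume that this local maximum is at $(0,0,I)$, and that
$$f=\alpha\ph+a,\qquad g=\beta\ph+b,\qquad\alpha,\beta>0,\qquad a,b\perp\ph.$$
Here $\eta:=\|a\|^2+\|b\|^2\to0$. We must show that $\eta=0$ for large $n$.

Modulo $i\R\ph$, the first variations of $\pi(z)\ph$ fill the complex span of the
$h_k$ with $|k|=1$, and those of $\ph_S$ fill the complex span of the $h_k$ with
$|k|=2$. So the Hermite coefficients of $a$ and $b$ satisfy
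\begin{equation}\label{eqorth}
a_k=b_k=0\quad(|k|\le1),\qquad\beta a_k+\alpha b_k=0\quad(|k|=2).
\end{equation}

{\em Step 2: The level set is close to a ball.}
Let $D=\{u>e^{-R}\}$. Since $u\to u_0$ uniformly, we have $r=o(1)$ on $D$. For
$|k|=1$, \eqref{eqherm} and \eqref{eqorth} give
$$\ip{\pi(z)g}{h_k}=\beta\gamma\zeta^k+\ip b{\pi(-z)h_k-h_k}
=\beta\gamma\zeta^k+O(\sqrt{\eta r}).$$
These $h_k$ are orthogonal to $f$. Hence on $D$
\begin{equation}\label{eqlower}
1-u\ge\sum_{|k|=1}|\ip{\pi(z)g}{h_k}|^2\ge(1-o(1))\,r.
\end{equation}
It follows that
$$R^{-1}\big(u(\sqrt Rz)-e^{-R}\big)_+\le\big(1-(1-o(1))\pi|z|^2\big)_+.$$
By \eqref{eqJ0} and \eqref{eqseq} the integrals of the two sides have the same
limit. So $\tilde s(z):=R^{-1/2}s(\sqrt Rz)$ converges to $\sqrt\pi|z|$ in
measure on $B_1$.

Two applications of \eqref{eqtri} give
$$\tilde s(y)\le\tilde s(z)+\tilde s(-z)+\tilde s(y-2z).$$
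Fix $\theta\in(0,1)$ and let $\sqrt\pi|y|\le1-\theta$. For large $n$, uniformly in
$y$, we can choose $z$ with $\sqrt\pi|z|\le\theta/8$ such that $\tilde s$ differs
from its limit by at most $\theta/12$ at each of the three points on the right.
Then $\tilde s(y)\le1-\theta/4$, and so $\sqrt Ry\in D$. Together with
\eqref{eqlower} this shows
\begin{equation}\label{eqsandwich}
B_{(1-o(1))R}\subset D\subset B_{(1+o(1))R}.
\end{equation}

{\em Step 3: A pointwise estimate on $B_{2R}$.}
Write $V=V(f,g)=\alpha\beta\gamma+L+M$, where
$$L=\beta V(a,\ph)+\alpha V(\ph,b),\qquad M=V(a,b).$$
By \eqref{eqherm} and \eqref{eqorth},
$$\re L=\gamma\re\sum_{|k|\ge3}\big(\beta a_k+(-1)^{|k|}\alpha b_k\big)
\frac{\bar\zeta^k}{\sqrt{k!}}.$$
So $\re L$ has mean zero on every sphere $r={\rm const}$. The Cauchy--Schwarz
inequality gives
\begin{equation}\label{eqL}
|\re L|\le C\sqrt\eta\,R^{3/2},\qquad|L|\le C\sqrt\eta\,R.
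\end{equation}
Let $N(z)=\|a-\pi(z)b\|^2$. Then $0\le N\le2\eta$ and $2\re M=\eta-N$. Moreover
$(\im M)^2\le\eta N$, since $\im M=\im\ip{a-\pi(z)b}{\pi(z)b}$.

For large $n$ we have $\re V\ge1/2$ on $B_{2R}$, and hence
$|V|\le\re V+(\im V)^2$. Using $\alpha\beta\le1-\eta/2$ and $1-\gamma\le r/2$, we
obtain $|V|\le\gamma+Y$ with
$$Y=\re L+\frac{\eta r}4-\Big(\frac12-2\eta\Big)N+C\eta R^2.$$
Since $Y^2\le C(\eta R^2+\eta N)$, squaring gives
\begin{equation}\label{eqpoint}
u-u_0\le2\gamma\re L+\frac{\eta r}2-(1-o(1))N+C\eta R^2.
\end{equation}

{\em Step 4: Integration.}
We start from
$$J(f,g;R)-J_0(R)=\int_D(u-u_0)-\int_{D\triangle B_R}|u_0-e^{-R}|.$$
On $B_{2R}$ we have $|u_0-e^{-R}|\ge|r-R|/2$. The function $2\gamma\re L$ has
integral zero over $B_R$ and is bounded by $\kappa:=C\sqrt\eta R^{3/2}$.
Therefore
$$\int_D2\gamma\re L-\int_{D\triangle B_R}|u_0-e^{-R}|
\le\int\Big(\kappa-\frac{|r-R|}2\Big)_+\le C\kappa^2R^{d-1}\le C\eta R^{d+2}.$$
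By \eqref{eqorth}, \eqref{eqmean} and Lemma \ref{lemlag}, the mean of $N$ over a
small sphere $r={\rm const}$ is at least
$$\eta-2\|a\|\|b\|\sup_{j\ge2}|y_j(r)|\ge\Big(1+\frac1d\Big)\frac{\eta r}2.$$
Now integrate \eqref{eqpoint} over $D$ and use \eqref{eqsandwich} and $N\ge0$.
Since $\int_{B_R}r$ is a constant multiple of $R^{d+1}$, the result is
$$0\le J(f,g;R)-J_0(R)\le-\Big(\frac1d-o(1)\Big)\,\eta\int_{B_R}\frac r2.$$
Hence $\eta=0$ for large $n$.
\end{proof}

\begin{proof}[End of proof of Theorem \ref{thsmall}]
By Lemmas \ref{lemglobal} and \ref{lemlocal}, no sequence of non-Gaussian pairs
can satisfy \eqref{eqseq}. So there is $R_0>0$ such that $J(f,g;R)<J_0(R)$
whenever $R\le R_0$ and $(f,g)$ is not Gaussian. For Gaussian pairs $J=J_0$. The
theorem now follows, with $A_0=|B_{R_0}|$, from \eqref{eqbath} and its equality
case.
\end{proof}

\subsection{Symmetry breaking for large sets}
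Fix an integer $k\ge1$, let $h=h_{(k,0,\dots,0)}$, and consider the pair
\begin{equation}\label{eqtrial}
f=\frac{\ph+\eps h}{\sqrt{1+\eps^2}},\qquad
g=\frac{\ph+(-1)^k\eps h}{\sqrt{1+\eps^2}}.
\end{equation}
For even $k$ we have $f=g$. By \eqref{eqherm},
\begin{equation}\label{eqVtrial}
V(f,g)=\frac{e^{-r/2}}{1+\eps^2}
\Big(1+\frac{2\eps\re\zeta_1^k}{\sqrt{k!}}+(-1)^k\eps^2L_k(|\zeta_1|^2)\Big).
\end{equation}

\begin{proof}[Proof of Theorem \ref{thbreak}]
Let $|B_R|=A$. By \eqref{eqVtrial},
$u=e^{-r}(1+\eps u_1+\eps^2u_2+O(\eps^3))$ on bounded sets, with
$$u_1=\frac{4\re\zeta_1^k}{\sqrt{k!}},\qquad
u_2=\frac{u_1^2}4+2(-1)^kL_k(|\zeta_1|^2)-2.$$
We use polar coordinates $(r,\vartheta)$ and denote the mean over $\vartheta$ by
$[\,\cdot\,]$, so that $\int F=\frac1{(d-1)!}\int[F]\,r^{d-1}dr$. With $E_j$ as in
\eqref{eqEj} we have $[u_1]=0$ and $[u_1^2]=8E_k$. Since
$\sum_j(-1)^j\binom kj=0$, we also have
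$$[u_2]=2(E_k-1)+2\sum_{j=1}^k(-1)^{k-j}\binom kj(E_j-1).$$

First we compute the loss on the ball. We need the identities
\begin{gather*}
\int_0^Re^{-r}r^{d-1}(E_j(r)-1)\,dr=-e^{-R}R^{d-1}\sum_{i=1}^jE_i(R),\\
\sum_{j=i}^k(-1)^j\binom kj=(-1)^i\binom{k-1}{i-1}.
\end{gather*}
The first is checked by differentiation and the second by Pascal's rule. With
$\mu=e^{-R}R^{d-1}/(d-1)!$ they give
\begin{equation}\label{eqloss}
\int_{B_R}u=G(A)-2\mu\eps^2\sum_{i=1}^k
\Big(1+(-1)^{k-i}\binom{k-1}{i-1}\Big)E_i(R)+O(\eps^3).
\end{equation}

Next we compute the gain from moving the boundary. Let
$$D=\big\{r^d<R^d+\eps\,d\,R^{d-1}u_1(R,\vartheta)\big\}.$$
To first order in $\eps$ this is a superlevel set of $u$. Since $[u_1]=0$, we have
$|D|=A$ exactly for small $\eps$. In the variable $v=r^d/d$ the boundary moves by
$\eps R^{d-1}u_1$, and $\partial_ve^{-r}=-e^{-r}r^{1-d}$. Taylor's formula
therefore gives
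\begin{equation}\label{eqgain}
\int_Du-\int_{B_R}u=\mu\eps^2\Big([u_1^2]-\frac12[u_1^2]\Big)\Big|_{r=R}+O(\eps^3)
=4\mu\eps^2E_k(R)+O(\eps^3).
\end{equation}
This cancels the term $i=k$ in \eqref{eqloss}.

For $k=3$ what remains is
$$\int_Du-G(A)=2\mu\eps^2\big(E_2(R)-2E_1(R)\big)+O(\eps^3).$$
As $E_2/E_1=R/(d+1)$, this is positive for small $\eps\ne0$ if $R>2d+2$. For $k=4$
what remains is
$$\int_Du-G(A)=4\mu\eps^2\big(E_3(R)-2E_2(R)\big)+O(\eps^3).$$
As $E_3/E_2=R/(d+2)$, this is positive for small $\eps\ne0$ if $R>2d+4$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{proplieb}]
Take $k=4$ in \eqref{eqtrial}, so that $f=g$, and put $\nu=2/p>2$. For all real
$y$,
$$|1+y|^p\le1+py+\tfrac12p(p-1)y^2+C_p|y|^3.$$
Under the probability density $\nu^{-d}e^{-pr/2}$ the mean of $|\zeta_1|^{2j}$ is
$j!\,\nu^j$. Hence the mean of $L_4(|\zeta_1|^2)$ is $(1-\nu)^4$. Inserting
\eqref{eqVtrial}, we get
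\begin{align*}
\nu^{-d}\int|V(f,f)|^p&\le1+p\eps^2\big((\nu-1)^4+(p-1)\nu^4-1\big)+O(\eps^3)\\
&=1-4(\nu-1)(\nu-2)\eps^2+O(\eps^3).
\end{align*}
This is less than $1$ for small $\eps\ne0$.
\end{proof}

\section{The limit of large volume}\label{seclarge}

To improve the exponential rate we need a cubic perturbation which stays
effective on the scale of $D$. We use a Gaussian with a cubic phase. Its Wigner
distribution is known to be expressible by the Airy function (see [GS]), but a
shift of contour is all that we need.

\begin{proof}[Proof of Theorem \ref{thexp}]
For $T>0$ let
$$f(t)=\ph(t)\,e^{-2\pi it^3/(3T)},\qquad g(t)=f(-t),\qquad N=2\pi T^2.$$
Introduce coordinates $(X,P)$ by $x=2TX$ and $\omega+x^2/(2T)=2TP$. Then
$dx\,d\omega=(2N/\pi)\,dX\,dP$. Substituting $t=x/2+Ty$ in the definition of $V$,
we find
$$V(f,g)=\sqrt2\,T\,e^{-NX^2}\int_\R e^{-N(y^2+\frac{2i}3y^3+2iPy)}\,dy.$$
If $y$ is replaced by $y+is$, the real part of the bracket in the exponent becomes
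$$(1-2s)y^2+\ell_s(P),\qquad\ell_s(P)=-s^2+\tfrac23s^3-2Ps.$$
So for every $s<1/2$ the contour may be shifted to $\R+is$, and
\begin{equation}\label{eqairy}
u\le\frac1{1-2s}\,e^{-2N(X^2+\ell_s(P))}.
\end{equation}

Fix $s_0\in(0,1/2)$ and put
$$\psi(P)=\max_{s\le s_0}\ell_s(P),\qquad\Psi=X^2+\psi(P),\qquad
\tau=s_0^2-\tfrac43s_0^3<\tfrac1{12}.$$
The function $s\mapsto\ell_s(P)$ is concave for $s<1/2$. If $P=s^2-s$ with
$s\le s_0$, its maximum is attained at $s$, and $\psi(P)=s^2-\frac43s^3$. If
$P<s_0^2-s_0$ then $\psi(P)\ge\ell_{s_0}(P)>\tau$. Because
$$\tfrac1{12}-s^2+\tfrac43s^3=\tfrac1{12}(1-2s)^2(1+4s),$$
the area of $\{\Psi\le\tau\}$ in the $(X,P)$-plane is at most
$$\int_{-1/4}^{1/2}(1-2s)^2\sqrt{\frac{1+4s}3}\,ds
=\frac{27}{16}\int_0^1(1-v)^2\sqrt v\,dv=\frac9{35}.$$

Given $A$, choose $T$ so that $A=18N/(35\pi)$. Then there is a set $D$ of area $A$
in the $(x,\omega)$-plane which contains $\{\Psi\le\tau\}$. By \eqref{eqairy},
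$$1-\Lambda(A)\le\int_{\R^2\setminus D}u
\le\frac{2N}{\pi(1-2s_0)}\,e^{-(2N-1)\tau}\iint e^{-\Psi}\,dX\,dP.$$
The last integral does not depend on $N$. It is finite since
$\psi\ge\max(\ell_{s_0},\ell_{-s_0})$. So the lower limit in the theorem is at
least $35\pi\tau/9$. Now let $s_0\to1/2$, so that $\tau\to1/12$.
\end{proof}

\section{Some open problems}\label{secopen}

Here we take $d=1$.

\begin{prob}(The transition)
Is $\{A:\Lambda(A)=G(A)\}$ an interval? Is it $(0,4]$?
\end{prob}
By Theorems \ref{thsmall} and \ref{thbreak} this set contains $(0,A_0]$ and is
contained in $(0,4]$.

\begin{prob}(Optimal sets of large area)
Is the supremum in \eqref{eqLambda} attained for $A>4$? If so, are the optimal
sets convex, and do they have a threefold symmetry after an affine symplectic
change of variables?
\end{prob}

\begin{prob}(The exponential rate)
Determine the growth of $-\log(1-\Lambda(A))$ as $A\to\infty$.
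\end{prob}
We have not optimized the constant in Theorem \ref{thexp}. If only convex sets
are admitted then the growth is at most $4A$. This follows from Theorem
\ref{thball}, since a plane convex set of area $A$ lies in an ellipse of area at
most $4A$.

\section*{Appendix: Basic time-frequency facts}

Apart from Lemma \ref{lemlag}, the material below is standard; see [Fo].

The function $V(f,g)$ is continuous, vanishes at infinity and is bounded by
$\|f\|\|g\|$. Every symplectic matrix $S$ has a unitary (metaplectic) operator $U$
with $V(Uf,Ug)=V(f,g)\circ S^{-1}$. By Williamson's theorem, every positive
definite quadratic form on $\R^{2d}$ can be brought to the form
$\sum c_j(x_j^2+\omega_j^2)$ by such an $S$.

By Plancherel's theorem the marginals of a spectrogram are
\begin{equation}\label{eqmarg}
\int u\,d\omega=\int|f(t)|^2|g(t-x)|^2dt,\qquad
\int u\,dx=\int|\hat f(\xi)|^2|\hat g(\xi-\omega)|^2d\xi.
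\end{equation}
Let $\sigma$ be the standard symplectic form. Moyal's identity
$\int V(f_1,g_1)\overline{V(f_2,g_2)}=\ip{f_1}{f_2}\overline{\ip{g_1}{g_2}}$,
applied with $f_1=g_1=\pi(z)g$ and $f_2=g_2=g$, shows that $p=|V(g,g)|^2$
satisfies
\begin{equation}\label{eqself}
p(z)=\int p(w)\cos2\pi\sigma(z,w)\,dw.
\end{equation}

Let $h_k$, $k\in\mathbb N_0^d$, be the orthonormal Hermite basis with $h_0=\ph$.
Put $\zeta=\sqrt\pi(x+i\omega)\in\C^d$, so that $r=|\zeta|^2$. With the Laguerre
polynomials $L_j(t)=\sum_i(-1)^i\binom jit^i/i!$ one has
\begin{equation}\label{eqherm}
\begin{gathered}
V(h_k,\ph)=e^{-r/2}\frac{\bar\zeta^k}{\sqrt{k!}},\qquad
V(\ph,h_k)=e^{-r/2}\frac{(-\zeta)^k}{\sqrt{k!}},\\
V(h_k,h_k)=e^{-r/2}\prod_{j=1}^dL_{k_j}(|\zeta_j|^2).
\end{gathered}
\end{equation}
The mean of $|\zeta_1|^{2j}/j!$ over the sphere $|\zeta|^2=r$ is
\begin{equation}\label{eqEj}
E_j(r)=\frac{r^j}{d(d+1)\cdots(d+j-1)},\qquad E_0=1.
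\end{equation}
The mean of the operators $\pi(z)$ over this sphere commutes with the metaplectic
action of $U(d)$. The spaces ${\rm span}\{h_k:|k|=j\}$ are irreducible and
mutually inequivalent under this action. So the mean acts on the $j$-th space as
a scalar, which by \eqref{eqherm} is
\begin{equation}\label{eqmean}
y_j(r)=e^{-r/2}\sum_{i=0}^j(-1)^i\binom jiE_i(r).
\end{equation}
We need a bound for $y_j$ that is uniform in $j$. Its proof uses Sonin's
classical monotonicity argument (see [Sz, Section 7.31]).

\begin{lem}\label{lemlag}
There is $r_0=r_0(d)>0$ such that for all $j\ge2$ and $0\le r\le r_0$
$$|y_j(r)|\le1-\Big(1+\frac1d\Big)\frac r2.$$
\end{lem}

\begin{proof}
Put $y=y_j$, $\nu=j+d/2$ and $q=\nu-r/4$. Laguerre's equation reads
$$ry''+d\,y'+qy=0,\qquad y(0)=1.$$
For $0\le r\le1$ the function $H=y^2+r(y')^2/q$ satisfies
$$H'=-\Big(2d-1-\frac r{4q}\Big)\frac{(y')^2}q\le0.$$
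In particular $|y|\le1$. Integrating $(r^dy')'=-r^{d-1}qy$ we get first
$|y'|\le\nu/d$, and then $y'=-(\nu/d)(1+O(\nu r))$. Hence for $\nu r\le1$
$$\sqrt{H(r)}\le1-\frac{2d-1}{2d^2}\,\nu r\,(1-C\nu r).$$
Since $\nu\ge2+d/2$, we have $\frac{2d-1}{2d^2}\nu\ge\frac12+\frac3{4d}$. As
$|y|\le\sqrt H$, the claim follows for $\nu r\le c_0$ with a small $c_0=c_0(d)$.
For $c_0/\nu\le r\le1$ monotonicity gives $|y(r)|\le\sqrt{H(c_0/\nu)}\le1-c$.
This is enough when $r\le r_0$ and $r_0$ is small.
\end{proof}

\section*{References}
{\footnotesize
\setlength{\parindent}{0pt}\setlength{\parskip}{3pt}

[AS] Abreu, L.D., Speckbacher, M., Donoho--Logan large sieve principles for
modulation and polyanalytic Fock spaces, Bull. Sci. Math. 171(2021), 103032.

[CGIKO] Chanillo, S., Grieser, D., Imai, M., Kurata, K., Ohnishi, I., Symmetry
breaking and other phenomena in the optimization of eigenvalues for composite
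membranes, Comm. Math. Phys. 214(2000), 315--337.

[D] Daubechies, I., Time-frequency localization operators: a geometric phase
space approach, IEEE Trans. Inform. Theory 34(1988), 605--612.

[FJ] Figalli, A., Jerison, D., Quantitative stability for sumsets in $\R^n$,
J. Eur. Math. Soc. 17(2015), 1079--1106.

[Fl] Flandrin, P., Maximum signal energy concentration in a time-frequency
domain, Proc. IEEE ICASSP (1988), 2176--2179.

[Fo] Folland, G.B., {\it Harmonic Analysis in Phase Space}, Princeton University
Press, 1989.

[GS] Ghose, S., Sanders, B.C., Non-Gaussian ancilla states for continuous
variable quantum computation via Gaussian maps, J. Modern Opt. 54(2007),
855--869.

[GGRT] G\'omez, J., Guerra, A., Ramos, J.P.G., Tilli, P., Stability of the
Faber--Krahn inequality for the short-time Fourier transform, Invent. Math.
236(2024), 779--836.

[L] Lieb, E.H., Integral bounds for radar ambiguity functions and Wigner
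distributions, J. Math. Phys. 31(1990), 594--599.

[LO] Lieb, E.H., Ostrover, Y., Localization of multidimensional Wigner
distributions, J. Math. Phys. 51(2010), 102101.

[LS] Lieb, E.H., Solovej, J.P., Proof of an entropy conjecture for Bloch coherent
spin states and its generalizations, Acta Math. 212(2014), 379--398.

[NRT] Nicola, F., Romero, J.L., Trapasso, S.I., On the existence of optimizers
for time-frequency concentration problems, Calc. Var. Partial Differential
Equations 62(2023), 21.

[NT] Nicola, F., Tilli, P., The Faber--Krahn inequality for the short-time
Fourier transform, Invent. Math. 230(2022), 1--30.

[Sz] Szeg\H{o}, G., {\it Orthogonal Polynomials}, 4th ed., Amer. Math. Soc., 1975.

[VC] Van Herstraeten, Z., Cerf, N.J., Quantum Wigner entropy, Phys. Rev. A
104(2021), 042211.

[VJC] Van Herstraeten, Z., Jabbour, M.G., Cerf, N.J., Continuous majorization in
quantum phase space, Quantum 7(2023), 1021.

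}

\end{document}
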